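\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sect}[2]{\vskip20pt\centerline{\bf \S\;#1\ \ #2}%
\setcounter{section}{#1}\setcounter{theorem}{0}\nopagebreak\vskip15pt}
\newcommand{\subs}[2]{\bigskip\noindent{\bf - #1 - #2}\par\nopagebreak\medskip}
\def\dem{\noindent{\sc Proof.~}}
\def\findem{\hfill$\square$\medskip}
\def\ZM{\mathbb Z}\def\QM{\mathbb Q}\def\FM{\mathbb F}\def\PM{\mathbb P}
\def\QC{\mathcal Q}\def\KC{\mathcal K}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Frac}{Frac}
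\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{Group algebras of torsion-free polycyclic-by-finite groups\\
in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a torsion-free polycyclic-by-finite group $G$ is determined,
among all groups, by its group algebra over any one field $k$. There is no
restriction on the characteristic. We show more precisely that each
isomorphism $kH\to kG$ is a group isomorphism, followed by a twist by a
character and by an inner automorphism. We obtain the same description for
Morita equivalences.
\end{abstract}

\sect{0}{Introduction}

In \cite{Hi}, Higman proved that if $G$ is a locally indicable group and $k$
is a field, then the units of $kG$ are the scalar multiples of the elements
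of $G$. Such a group can therefore be read off from its group algebra. The
isomorphism problem for torsion-free groups asks whether $kG\simeq kH$
implies $G\simeq H$ as soon as $G$ is torsion-free.

A positive answer would follow from the unit conjecture, but this conjecture
is false. Gardam found nontrivial units in characteristic $2$ (\cite{G1}),
Murray in all positive characteristics (\cite{Mu}), and Gardam in
characteristic $0$ (\cite{G2}); see \cite{BM} for integer coefficients. All
these units belong to the algebra of the Hantzsche--Wendt group, which is
polycyclic. So Higman's argument already breaks down for torsion-free
polycyclic-by-finite groups, which are the only groups whose algebras are
known to be Noetherian domains.

Other methods apply to parts of this class. Farkas treated the integral
group rings of crystallographic groups (\cite{Fa}); for $C^*$-algebras of
virtually abelian groups, see \cite{CLMW}. Farkas, Schofield, Snider and
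Stafford recovered a finitely generated torsion-free nilpotent group from
the skew field of fractions of its group algebra (\cite{FSSS}, see also
\cite{LW}). They also showed that this skew field does not determine a
torsion-free supersolvable group.

\smallskip

In this paper, we solve the problem for all torsion-free
polycyclic-by-finite groups and all fields, and we describe all the
isomorphisms (the statements are in Section 1). Nontrivial units turn out to
contribute only inner automorphisms.

Let us explain where the difficulty lies. If $G$ maps onto $\ZM$, then $kG$
is a $\ZM$-graded domain, its units are homogeneous, and one can argue by
induction. In general, only a subgroup of finite index maps onto $\ZM$, and
one must show that $kG$ remembers such a subgroup. When $G$ is virtually
abelian, this means recovering a torus from its quotient by a finite group.
In characteristic $p$, the order of this group may be divisible by $p$. The
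quotient map is then wildly ramified, and a torus has many \'etale covers
which are not tori. We replace ramification theory by a comparison of
valuations, based on symbols in Milnor $K$-theory, which is insensitive to
the characteristic.

For a general $G$, we apply this comparison to many quotients of $kG$ which
are finite over their centres. It produces an idempotent matrix over each
quotient. We then show that these idempotents have bounded valuation and
bounded degree, and deduce that they come from a single idempotent over a
skew field of fractions.

\smallskip

Several ingredients have classical models. Valuations were used to study
modules over abelian groups by Bieri and Groves (\cite{BG}). Lemma
\ref{reflexive} belongs to Brown's theory of divisorial ideals (\cite{Br}),
Lemma \ref{unique} is the usual support argument for normalizing units (see
\cite{Ma}), and Lemma \ref{finite} is a relative of Theorem E of Roseblade
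(\cite{Ro}). The passage from quotients at roots of unity to the generic
situation is analogous to Di Vizio's theorem on $q$-difference equations
(\cite{DV}). We prove the forms of these statements which we need.

\sect{1}{Outline of results}

Let $k$ be a field, let $G$ be a torsion-free polycyclic-by-finite group,
and let $H$ be an arbitrary group. We set $A=kG$ and $A'=kH$. Morphisms of
algebras are $k$-linear, and $k$ acts centrally on all bimodules. We write
$b_1(G)=\dim H_1(G,\QM)$.

\begin{definition}
A {\it monomial generator} of an $(A,A')$-bimodule $M$ is an element $m$,
which is a basis of $M$ both over $A$ and over $A'$, and such that
$k^\times Gm=k^\times mH$.
\end{definition}

\noindent
For such an element, there are a group isomorphism $\sigma:G\to H$ and a
character $\lambda:G\to k^\times$, such that
\begin{equation}\label{monomial}
gm=\lambda(g)\,m\,\sigma(g)\qquad(g\in G).
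\end{equation}
Our main result is:

\begin{theorem}\label{main}
Every invertible $(kG,kH)$-bimodule has a monomial generator.
\end{theorem}

\begin{corollary}\label{cor}
$\hbox{~}$
\begin{description}
\item[1)] If $kH$ is isomorphic, or only Morita equivalent, to $kG$, then
$H\simeq G$.
\item[2)] Every isomorphism $kH\to kG$ has the form
$h\mapsto\mu(h)\,u^{-1}\tau(h)u$, where $\tau:H\to G$ is a group
isomorphism, $\mu$ is a character of $H$ and $u$ is a unit of $kG$.
\item[3)] We have $\Pic_k(kG)=\Out_k(kG)=\Hom(G,k^\times)\rtimes\Out(G)$.
\end{description}
\end{corollary}

\noindent
Passing to a residue field, we see that an isomorphism of $R$-algebras
$RG\simeq RH$, over any nonzero commutative ring $R$, implies $G\simeq H$.

\begin{remark}
In Theorem \ref{main}, it is not enough to assume that $G$ has no nontrivial
finite normal subgroup. In characteristic $2$, the algebra of the infinite
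dihedral group is $k\langle a,b\rangle/(a^2,b^2)$. The automorphism
$(a,b)\mapsto(ca,b)$, where $c\in k^\times$, multiplies the central element
$ab+ba$ by $c$. This element is fixed by all the automorphisms of the form 2).
\end{remark}

The proof is an induction, which relies on the following notion. Let $M$ be
an invertible $(A,A')$-bimodule.

\begin{definition}
A {\it partial grading} of $M$ consists of a group $\Gamma$, of surjective
morphisms $G\to\Gamma$ and $H\to\Gamma$, denoted by a bar, and of a nonzero
sub-bimodule $N=\bigoplus_{\gamma\in\Gamma}N_\gamma$ of $M$, such that
$gN_\gamma h=N_{\bar g\gamma\bar h}$. Its {\it kernel} is the kernel of
$G\to\Gamma$.
\end{definition}

\begin{proposition}\label{induction}
$\hbox{~}$
\begin{description}
\item[1)] Assume that $M$ has a partial grading with kernel $G_1$, and that
Theorem \ref{main} holds for $G_1$. Then $M$ has a monomial generator.
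\item[2)] The kernel of any surjective morphism $G\to\ZM$ is the kernel of a
partial grading of $M$.
\end{description}
\end{proposition}

\noindent
This is proved in Section 2. The essential step is then:

\begin{theorem}\label{cover}
Assume that $k$ is algebraically closed and that $G\neq1$. Then $M$ has a
partial grading whose kernel $G_1$ has finite index in $G$ and satisfies
$b_1(G_1)>0$.
\end{theorem}

\noindent
We prove it in Section 3 when $G$ is virtually abelian, and in Sections 4
and 5 in the other cases. Both proofs use a commutative statement, Theorem
\ref{tori}. Theorem \ref{main} and its corollary are derived in Section 6.

\sect{2}{Gradings of invertible bimodules}

This section contains the proof of Proposition \ref{induction}. We first
study the ranks of $M$ (a) and the reflexive ideals of $A$ (b). The
proposition is proved in (c) and (d). The field $k$ is arbitrary.

\subs{a}{Skew fields of fractions}

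The algebra $A$ is Noetherian and has finite global dimension (see
\cite{Pa}). It is a domain (\cite{FS,Cl}), and its finitely generated
projective modules are stably free (\cite{Mo}). We set $\QC=\Frac A$.

\begin{lemma}\label{rank}
$A'$ is a Noetherian domain, and $M$ has rank one over $A$ and over $A'$. If
$\QC'=\Frac A'$, then $\QC\otimes_AM=M\otimes_{A'}\QC'$.
\end{lemma}

\dem
$A'$ is Noetherian by Morita invariance. The trivial right $A'$-module has
the form $S\otimes_AM$, where $S$ is finite dimensional. If $r$ is the rank
of the stably free $A$-module $M$, we get $1=r\dim S$, so $r=1$. Therefore
$A'=\End_A(M)^{\rm op}$ is a domain. If $M$ had rank $\geq2$ over $A'$,
there would be nonzero $\varphi\in\Hom_{A'}(M,A')$ and $m\in M$ with
$\varphi(m)=0$. Then $m\varphi(-)$ would be a nonzero element of
$\End_{A'}(M)=A$ with square zero, which is impossible.

The nonzero elements of $A'$ act injectively, hence bijectively, on the line
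$\QC\otimes_AM$. So this line contains $M\otimes_{A'}\QC'$. By symmetry, the
latter space is stable under $\QC$, so they are equal.
\findem

We denote this $(\QC,\QC')$-bimodule by $V$. The lemma implies that all
subgroups of $H$ are finitely generated, and that their algebras are
Noetherian domains. If $G_0$ has finite index in $G$, then
$\QC=\Frac(kG_0)\,A=A\,\Frac(kG_0)$, and the same holds for $H$.

\subs{b}{Reflexive ideals}

Let us say that $f\in A\setminus\{0\}$ is {\it special} if conjugation by
$f$ in $\QC$ maps $k^\times G$ onto itself. Special elements satisfy
$fA=Af$, and they are stable under products.

\begin{lemma}\label{reflexive}
Let $J\neq0$ be a two-sided ideal of $A$, which is reflexive as a left
module. Then $J=Af$, where $f$ is special.
\end{lemma}

\dem
Let $G_0$ be a solvable normal subgroup of finite index. Each nonzero ideal
of $A$ meets $kG_0$ nontrivially. By Zalesskii's theorem (\cite{Pa}, Chapter
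9, \S1), $G_0$ has a characteristic subgroup with finite conjugacy classes,
whose algebra meets all nonzero ideals of $kG_0$. This subgroup is
torsion-free, hence abelian. Let $Y$ be a maximal abelian normal subgroup of
$G$ containing it. Then $C_G(Y)/Y$ has no nontrivial finite normal subgroup,
because a torsion-free central-by-finite group is abelian.

The ring $kY$ is factorial. If $f\in kY$ is nonzero and the ideal $f\,kY$ is
$G$-stable, then $gfg^{-1}\in f\,k^\times Y$ for each $g$, so $f$ is
special. Let us prove:

\smallskip
$(*)$ {\it if $\mathfrak p$ is a prime of height one of $kY$ with finite
$G$-orbit, and if $f$ generates the product of the primes in this orbit,
then $Af$ is a prime ideal.}
\smallskip

Let $S$ be the stabilizer of $\mathfrak p$ and $\kappa=\Frac(kY/\mathfrak
p)$. After inverting the regular elements of $kY/(f)$, the ring $A/Af$
becomes a matrix algebra over the crossed product $\kappa*(S/Y)$. Let $I$ be
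the kernel of the action of $S$ on $\kappa$, and let $E/Y$ be the largest
finite normal subgroup of $I/Y$. According to \cite{MP}, $\kappa*(S/Y)$ is
prime as soon as $\kappa*(E/Y)$ is prime.

The elements of $C_E(Y)/Y$ have finite order and finitely many conjugates in
$G/Y$, so $C_E(Y)=Y$. The kernel of $Y\to\kappa^\times$ has rank $\leq1$,
and it contains $[E,Y]$. So if $E\neq Y$, there is a primitive $y\in Y$,
such that each nontrivial element of the finite group $E/Y$ is a reflection
inverting $y$ and acting trivially on $Y/\langle y\rangle$. The product of
two such reflections is unipotent, so $E=Y\cup sY$. Then $\kappa$ is the
function field of the torus with character group $Y/\langle y\rangle$ over a
finite extension of $k$, and $\kappa*(E/Y)=\kappa[X]/(X^2-s^2)$. If $s^2$
were a square in $\kappa$, we would have $s^2\in b^2\langle y\rangle$ with
$b\in Y$. Then $(sb^{-1})^2$ would belong to $\langle y\rangle$ and commute
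with $s$, so it would be $1$. Since $G$ is torsion-free, this is impossible.
So $\kappa*(E/Y)$ is a field, which proves $(*)$.

Assume now that $J\neq A$, and set $J^*=\{q\in\QC\,|\,Jq\subset A\}$. By
reflexivity, there exists $q\in J^*\setminus A$. Let $f$ be a greatest
common divisor of the elements of $J\cap kY$. Since $A$ is free over $kY$,
we have $fq\in A$; since $f$ is special, $qf\in A$. Write $f=f_1\cdots f_r$,
where the $f_i$ are as in $(*)$. After replacing $q$ by some $qf_1\cdots
f_{i-1}$, we have $q\in J^*\setminus A$ and $qf_i\in A$. Then
$J\,qf_i\subset Af_i$ and $qf_i\notin Af_i$, so $J\subset Af_i$. The ideal
$Jf_i^{-1}$ is reflexive, and it strictly contains $J$ because
$\bigcap_nAf_i^n=0$. We conclude by Noetherian induction.
\findem

\begin{lemma}\label{sub}
Let $N\neq0$ be a sub-bimodule of $M$, which is reflexive over $A$. Then $N$
is invertible. If $N$ has a monomial generator, then so has $M$.
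\end{lemma}

\dem
We have $N=JM\simeq J\otimes_AM$ for a two-sided ideal $J$. As a left
module, $J$ is a direct summand of a power of $N$, so it is reflexive.
Therefore $N=fM$, where $f$ is special, and $N$ is invertible. If $m$ is a
monomial generator of $N$, then $f^{-1}m$ is a monomial generator of $M$.
\findem

\subs{c}{Proof of Proposition \ref{induction}, 1)}

\begin{lemma}\label{unique}
A unit of $A$ which normalizes $k^\times G$ belongs to $k^\times G$. Two
monomial generators of a bimodule differ by an element of $k^\times G$.
\end{lemma}

\dem
Let $u$ be such a unit. We may assume that its support contains $1$. There
is an automorphism $\tau$ of $G$ with $ug\in k^\times\tau(g)u$, so $G$ acts
on the support of $u$ by $x\mapsto\tau(g)xg^{-1}$. A subgroup of finite
index acts trivially. Taking $x=1$, we see that $\tau$ is the identity on
this subgroup, which therefore centralizes the support. The elements of $G$
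with finitely many conjugates form a torsion-free abelian group, and $u$ is
a unit of its algebra. So $u\in k^\times G$. If $m$ and $um$ are monomial
generators, then $u$ is a unit normalizing $k^\times G$.
\findem

Let $N$ be a partial grading, and let $G_1$ and $H_1$ be the kernels of the
maps to $\Gamma$. The dual of a finitely generated graded $A$-module is
graded. So the bidual of $N$, which is a sub-bimodule of $M$, is again a
partial grading, and we may assume that $N$ is reflexive. By Lemma
\ref{sub}, $N$ is invertible, and it suffices to find a monomial generator
of $N$.

The inverse $N^{-1}=\Hom_A(N,A)$ is graded, and $A$ and $A'$ are strongly
graded by $\Gamma$. So $N=A\otimes_{kG_1}N_1=N_1\otimes_{kH_1}A'$. The
neutral components of the isomorphisms $N\otimes_{A'}N^{-1}\simeq A$ and
$N^{-1}\otimes_AN\simeq A'$ show that $N_1$ is an invertible
$(kG_1,kH_1)$-bimodule. By assumption, it has a monomial generator $m$,
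which is a basis of $N$ on each side. If $\bar g=\bar h$, then $gmh^{-1}$ is
another monomial generator of $N_1$. By Lemma \ref{unique}, it belongs to
$k^\times G_1m=k^\times mH_1$. Therefore $k^\times Gm=k^\times mH$.
\findem

\subs{d}{Construction of partial gradings}

\noindent{\sc Proof of Proposition \ref{induction}, 2).~}
Let $G_1$ be the kernel, let $t\in G$ be a preimage of $1$, and set
$D=\Frac(kG_1)$. Then $D\otimes_{kG_1}M$ is a projective module of rank one
over the skew Laurent polynomial ring $D[t^{\pm1}]$. This ring is a
principal ideal domain, so the module has a basis $m$. Its units are
homogeneous, so for $h\in H$, we have $mh\in D^\times t^{\chi(h)}m$, where
$\chi:H\to\ZM$ is a morphism. Set $N_i=M\cap Dt^im$. These spaces are
nonzero, and their sum $N$ is a sub-bimodule. Each coset of $\chi(H)$ in
$\ZM$ gives a nonzero direct summand of the right $A'$-module $N$. Since $N$
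is torsion-free of rank one, $\chi$ is surjective.
\findem

Finite gradings will be obtained from:

\begin{lemma}\label{decomposition}
Let $G_0\subset G$ and $H_0\subset H$ be normal subgroups of finite index.
Let $V=\bigoplus_{i\in I}V_i$ be a decomposition into nonzero
$(\Frac(kG_0),\Frac(kH_0))$-bimodules, which are permuted by $G$ and by $H$.
Then the stabilizer of $V_i$ in $G$ is the kernel of a partial grading of
$M$.
\end{lemma}

\dem
The sum of the $V_i$ over a $G$-orbit is a $\QC$-subspace of $V$, so $G$ is
transitive on $I$. In the same way, $H$ is transitive. The two actions
commute, so they identify $I$ with a common quotient group of $G$ and $H$.
We take $N=\bigoplus_i(M\cap V_i)$, which is nonzero since
$V=\Frac(kG_0)\,M$.
\findem

\sect{3}{Tori with a common quotient}

From now on and until the end of Section 5, $k$ is algebraically closed.

\subs{a}{The support of a finite group}

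Let $F$ be a group acting with finite image on a finite dimensional
$\QM$-vector space $W$. We denote by $\supp(F)$ the smallest subspace
$W_1\subset W$ such that $(\Lambda W)^F\subset\Lambda W_1$. It is
$F$-stable, and it can only increase when $F$ is replaced by a subgroup. A
reflection $s$ satisfies $(\Lambda W)^s=\Lambda(W^s)$. So {\it the
reflections contained in $F$ act trivially on $\supp(F)$}.

If $L$ is a lattice, each automorphism of the algebra $kL$ acts on
$(kL)^\times/k^\times=L$, hence on $L_\QM=L\otimes\QM$.

\begin{theorem}\label{tori}
Let $L$ and $L'$ be lattices. Let $F\subset\Aut(kL)$ and
$F'\subset\Aut(kL')$ be finite groups, which act faithfully on $L$ and $L'$.
Assume that $(kL)^F$ and $(kL')^{F'}$ are identified with the same algebra
$Z$. Let $F^0$ be the kernel of the action of $F$ on $\supp(F)\subset
L_\QM$. Then $(kL)^{F^0}$ is \'etale over $Z$ in codimension one, and it
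embeds in $kL'$ as a $Z$-algebra.
\end{theorem}

\subs{b}{Proof of Theorem \ref{tori}}

Let $\KC$ be a compositum of $k(L)=\Frac(kL)$ and $k(L')$ over $\Frac Z$. It
is Galois over $\Frac Z$. By a valuation, we mean a Krull valuation $w$ of
$\KC$ which is trivial on $k$. We tensor its value group with $\QM$, so that
$w$ defines linear maps on $L_\QM$ and on $L'_\QM$. There are valuations
which are injective on $L'$ (resp., on $L$), namely the extensions of the
monomial valuations attached to total orders.

\begin{lemma}\label{symbols}
There is a bijection $(\Lambda^jL_\QM)^F\to(\Lambda^jL'_\QM)^{F'}$,
$\theta\mapsto\theta'$, such that $\Lambda^jw(\theta)=\Lambda^jw(\theta')$
for every valuation $w$.
\end{lemma}

\dem
We use the Milnor groups $K_j^M$, with their norms and residues (\cite{GS},
Chapter 7). Since $w(a)\wedge w(1-a)=0$, each valuation defines a map
$\Lambda^jw$ on $K_j^M(\KC)$, taking $\{a_1,\dots,a_j\}$ to
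$w(a_1)\wedge\cdots\wedge w(a_j)$.

Let $x_1,\dots,x_d$ be a basis of $L'$. Let $\alpha\in K_j^M(k(L'))$ be
unramified, by which we mean that its residues along all the divisors of
$\Spec kL'$ vanish. Then $\alpha$ is a sum of symbols with entries in
$k^\times\cup L'$. Indeed, Milnor's exact sequence for the variable $x_d$
gives $\alpha=\alpha_0+\{x_d\}\alpha_1$, where $\alpha_0$ and $\alpha_1$ are
defined over $k(x_1,\dots,x_{d-1})$. Taking residues along the divisors
which do not involve $x_d$, we see that $\alpha_0$ and $\alpha_1$ are
unramified, and we proceed by induction on $d$.

Let $\theta\in(\Lambda^jL)^F$, and lift it to a sum $\tilde\theta$ of
symbols with entries in $L$. These entries are units of the integral closure
of $kL'$ in $\KC$. So the norm $\alpha$ of $\tilde\theta$ from $\KC$ to
$k(L')$ is unramified. Therefore there is $\theta''\in\Lambda^jL'$, such
that $\Lambda^jw(\alpha)=\Lambda^jw(\theta'')$ for all $w$. On the other
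hand, the image of $\alpha$ in $K_j^M(\KC)$ is the sum of the conjugates of
$\tilde\theta$ under $\Gal(\KC/k(L'))$. This group acts on $kL$ through $F$,
so $\Lambda^jw(\alpha)=[\KC:k(L')]\,\Lambda^jw(\theta)$. We set
$\theta'=\theta''/[\KC:k(L')]$.

Taking $w$ injective on $L'$, we see that $\theta'$ is unique. Replacing $w$
by its conjugates, we see that $\theta'$ is $F'$-invariant. The inverse map
is obtained by exchanging $L$ and $L'$.
\findem

Let $w$ be injective on $L'$. The lemma implies that $w(\supp(F'))\subset
w(\supp(F))$, so
$$\dim\supp(F')\leq\dim w(\supp(F))\leq\dim\supp(F).$$
By symmetry, the extreme terms are equal. So $w$ is injective on $\supp(F)$.
An element of $\Gal(\KC/k(L'))$ which preserves the valuation ring of $w$
acts trivially on the ordered value group, since it has finite order. We
get:

\smallskip
$(**)$ {\it if $w$ is injective on $L'$, then its decomposition group in
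$\Gal(\KC/k(L'))\subset F$ is contained in $F^0$.}
\smallskip

A nontrivial element of $F$ which fixes a divisor of $\Spec kL$ pointwise
acts on $L$ as a reflection, so it belongs to $F^0$. The inertia groups of
$F/F^0$ in codimension one are therefore trivial. This proves the first
assertion of the theorem.

Set $E=k(L)^{F^0}$, and view $\Spec kL'$ as the complement of the coordinate
hyperplanes in $\PM^d$. By the first assertion, the Galois extension
$E\,k(L')$ of $k(L')$ is unramified along the divisors of $\Spec kL'$. The
valuation attached to a coordinate hyperplane can be refined to a monomial
valuation which is injective on $L'$. So each of its extensions to $\KC$ has
a refinement $w$ which is injective on $L'$. Its inertia group acts
trivially on its residue field, so this group preserves $w$. By $(**)$, it
acts trivially on $E$.

Thus $E\,k(L')$ is unramified along all the divisors of $\PM^d$. By purity
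of the branch locus, and since $\PM^d$ is simply connected (\cite{SGA},
Expos\'es X and XI), we have $E\subset k(L')$. Taking integral closures of
$Z$, we get $(kL)^{F^0}\subset kL'$.
\findem

\subs{c}{Virtually abelian groups}

Let us call an algebra {\it small of dimension $d$} if it is a nonzero
finite product of prime algebras, each of which is a finite module over a
finitely generated centre of dimension $d$. This property is Morita
invariant. The {\it rank} of a virtually abelian group means its Hirsch
length.

\begin{lemma}\label{image}
If a quotient of $A$ (resp., of $A'$) is small of dimension $d$, then the
image of $G$ (resp., of $H$) in it is virtually abelian of rank $\geq d$.
\end{lemma}

\dem
The image in each prime factor is an irreducible linear group over an
algebraically closed field, and all its subgroups are finitely generated. It
is virtually solvable by the Tits alternative, hence virtually abelian by
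Malcev's theorem (see \cite{We}). The bound on the rank follows by comparing
Gelfand--Kirillov dimensions.
\findem

\noindent{\sc Proof of Theorem \ref{cover} when $G$ is virtually abelian.~}
By Lemmas \ref{rank} and \ref{image}, $H$ is also torsion-free and virtually
abelian. So $G$ and $H$ are extensions of finite groups $F$ and $F'$ by
faithful lattices $L$ and $L'$. The bimodule $M$ identifies the centres
$(kL)^F$ and $(kL')^{F'}$ with one algebra $Z$.

Each element of $F$ fixes a nonzero vector of $L$, namely a power of one of
its lifts. Hence
$$\sum_j(-1)^j\dim(\Lambda^jL_\QM)^F=\frac1{|F|}\sum_{f\in F}\det(1-f)=0.$$
So there is a nonzero invariant of odd degree, and $\supp(F)\neq0$. Let
$G_1$ be the preimage of $F^0$ in $G$. Then
$b_1(G_1)=\dim L_\QM^{F^0}>0$.

By Theorem \ref{tori}, the Galois extension $E=k(L)^{F^0}$ of $\Frac Z$ is
split by $k(L')$. Therefore $V=\bigoplus_\iota V_\iota$, where $\iota$ runs
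over the embeddings $E\to k(L')$ over $Z$, and
$$V_\iota=\{v\in V\,|\,ev=v\iota(e)\hbox{ for all }e\in E\}.$$
Both $G$ and $H$ permute these spaces, and $G/G_1$ does so simply
transitively. Lemma \ref{decomposition} gives the result.
\findem

\sect{4}{Quotients which are finite over their centres}

In this section and the next one, $G$ is not virtually abelian. We describe
the small quotients of maximal dimension (a), show that there are enough of
them (b), and control their symmetries (c). We then split $M$ over these
quotients (d).

Let $d$ be the maximum of $b_1$ over the subgroups of finite index of $G$.
By Malcev's theorem (see \cite{Se}), $G$ has a normal subgroup $G_0$ of
finite index, such that $b_1(G_0)=d$, and such that the kernel $K$ of
$$G_0\to L:=H_1(G_0,\ZM)/\hbox{torsion}$$
is nilpotent. If $G$ is virtually nilpotent, we choose $G_0$ nilpotent.

\subs{a}{Standard quotients}

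Let $\Gamma$ be a finitely generated virtually abelian group of rank $e$.
Let $\Omega$ be its largest finite normal subgroup, and let $\Delta$ be the
subgroup of elements with finitely many conjugates. Then $\Delta/\Omega$ is
a lattice of rank $e$, on which the finite group $\Gamma/\Delta$ acts
faithfully. Let $\Sigma\neq0$ be a semisimple quotient of $k\Omega$ by a
$\Gamma$-stable ideal. The crossed product $\Sigma*(\Gamma/\Omega)$ is a
quotient of $k\Gamma$, which we call {\it standard of rank $e$}. Let $C$ be
the centre of $\Sigma*(\Delta/\Omega)$.

\begin{lemma}\label{standard}
$\hbox{~}$
\begin{description}
\item[1)] $C$ is a product of algebras $C_i$, indexed by the $\Delta$-orbits
of simple $\Sigma$-modules. As a $\Delta/\Omega$-graded algebra, $C_i$ is
the algebra of a sublattice of finite index. Each element of $\Delta$ has a
power whose image lies in $C$.
\item[2)] $\Sigma*(\Gamma/\Omega)$ is small of dimension $e$ and projective
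over $C$. Its centre is $C^{\Gamma/\Delta}$.
\item[3)] Every quotient of $k\Gamma$ which is small of dimension $e$ is
standard.
\end{description}
\end{lemma}

\dem
By the Skolem--Noether theorem, the factor of $\Sigma*(\Delta/\Omega)$
attached to an orbit is a matrix algebra over a twisted group algebra of its
stabilizer in $\Delta/\Omega$. The centre of $\Delta$ has finite index. So
the centre of this twisted group algebra is the algebra of a sublattice of
finite index, over which it is free. This proves 1).

The stabilizer of $C_i$ in $\Gamma/\Delta$ acts faithfully on $C_i$. So over
the fraction field of a factor of $C^{\Gamma/\Delta}$, the algebra $C$
becomes Galois with group $\Gamma/\Delta$, and $\Sigma*(\Gamma/\Omega)$
becomes central simple. This gives 2).

A small quotient kills the nilpotent ideal $\rad(k\Omega)k\Gamma$. So it is
a quotient of the standard algebra attached to $k\Omega/\rad(k\Omega)$. A
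proper quotient of a prime factor of this algebra has dimension $<e$, whence
3).
\findem

The bimodule $M$ gives a bijection between the quotients of $A$ and of $A'$,
and corresponding quotients are Morita equivalent. By Lemmas \ref{image} and
\ref{standard}, the virtually abelian quotients of $G$ and of $H$ have the
same maximal rank. So $d$ is also the maximum of $b_1$ over the subgroups of
finite index of $H$, and {\it the standard quotients of rank $d$ of $A$ and
of $A'$ correspond to each other.}

Let $H_2$ be a normal subgroup of finite index of $H$ with $b_1(H_2)=d$. The
space $H_1(H_2,\QM)$ does not change when $H_2$ is made smaller. Let $H_0$
be the kernel of the action of $H$ on this space, and set
$$B=kH_0,\qquad L'=H_1(H_0,\ZM)/\hbox{torsion}.$$
If $\Gamma'$ is a virtually abelian quotient of $H$ of rank $d$, then
$(\Delta'/\Omega')_\QM=H_1(H_2,\QM)$. So $H_0$ is the preimage of $\Delta'$,
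and $\Delta'/\Omega'=L'$. Consequently, the image of $B$ in a standard
quotient $\bar A'$ of rank $d$ is the $L'$-graded algebra $\bar
B=\Sigma'*L'$, and $\bar A'=A'\otimes_B\bar B$.

\subs{b}{Making an element invertible}

\begin{lemma}\label{finite}
Let $N$ be a finitely generated torsion-free nilpotent group, and let $P$ be
a polycyclic-by-finite group of automorphisms of $N$. Let $a\in
kN\setminus\{0\}$ and $n\geq1$. There is a simple $kN$-module $U$, on which
$N$ acts through a finite group of order prime to $n$, and on which all the
$\gamma(a)$, $\gamma\in P$, are invertible.
\end{lemma}

\dem
It suffices to find a nonzero finite dimensional module with these
properties. We use induction on the Hirsch length, the case $N=1$ being
clear. If a product acts invertibly on $U$, then so do its factors. So we
may replace $P$ by a subgroup of finite index, provided that we replace $a$
by a product of finitely many of its conjugates.

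We may thus assume that $P$ is triangularizable over $\bar\QM$ on the centre
of $N$. Choose a simple $\QM P$-submodule of the rationalized centre, and
let $Y$ be its intersection with the centre. Then $N/Y$ is torsion-free.
There is a nonzero morphism $\xi$ from $Y$ to a number field, such that
$\xi\circ\gamma=\lambda(\gamma)\xi$ for $\gamma\in P$. It is injective by
simplicity, and the $\lambda(\gamma)$ are algebraic units. Choose an odd
prime $\ell$, invertible in $k$ and prime to $n$, such that this number
field embeds in $\QM_\ell$. We may assume that $\xi(Y)\subset\ZM_\ell$.

Expand $a$ along a transversal of $Y$, and let $\sum_yc_y\,y\in kY$ be one
of its nonzero coefficients. Let $k_0\subset k$ be a finitely generated
field containing the $c_y$ and the $\ell$-th roots of unity. Let $\ell^c$ be
the number of roots of unity of $\ell$-power order in $k_0$. If $\omega\in
k$ has order $\ell^{c+e}$, then it has degree $\ell^e$ over $k_0$. So powers
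of $\omega$ whose exponents are distinct modulo $\ell^e$ are linearly
independent over $k_0$. For $e$ large, we get
$$\sum_yc_y\,\omega^{u\xi(y)}\neq0\qquad\hbox{for all }u\in\ZM_\ell^\times.$$
Set $\zeta=\omega^\xi$ and $R_\zeta=kN/(y-\zeta(y),\,y\in Y)$. This is a
twisted group algebra of $N/Y$, hence a domain, and all the $\gamma(a)$ are
nonzero in it. Shrinking $P$ once more, we may assume that $P$ fixes $\zeta$
and that $a$ is nonzero in $R_\zeta$.

The torsion subgroup of $N/\ker\zeta$ is the $\ell$-group $Y/\ker\zeta$. By
Gruenberg's theorem (see \cite{Se}), $N/\ker\zeta$ has a torsion-free
characteristic subgroup $N_2$, whose index is a power of $\ell$. The domain
$R_\zeta$ is free of finite rank over $kN_2$. So $aR_\zeta$ contains a
nonzero element $a_2$ of $kN_2$. Let us apply the induction hypothesis to
$N_2$, to $a_2$, and to the group generated by $P$ and the inner
automorphisms of $N$. We get a module $U_2$, and we set
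$U=R_\zeta\otimes_{kN_2}U_2$. The $\gamma(a_2)$ are invertible on $U$, hence
so are the $\gamma(a)$. The image of $N$ in $\GL(U)$ is finite, and its
order is prime to $n$.
\findem

\subs{c}{A character with a small stabilizer}

\begin{lemma}\label{character}
There exist a character $\xi:K\to k^\times$ of finite order, and a nonzero
$G$-stable subspace $W\subset L_\QM$, such that the stabilizer $G_\xi$ of
$\xi$ in $G$ satisfies $W\subset\supp(G_\xi)$.
\end{lemma}

\dem
We fix a $G$-invariant Euclidean form on $L_\QM$. The primes below are
chosen invertible in $k$, and we embed the corresponding additive groups
$\FM_\ell$ in $k^\times$.

Assume first that $G_0$ is nilpotent. It is not abelian, so the lattice
$X=\Hom(K,\ZM)^{G_0}$ is nonzero. The group $G$ acts on it through a finite
quotient. Choose $v\in X$ with trivial stabilizer in this quotient. Let
$\xi$ be its reduction modulo a prime which separates the elements of $Gv$.
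Then $G_\xi$ acts trivially on $X$. Each $u\in X\setminus\{0\}$ defines a
nonzero alternating form $(x,y)\mapsto u([x,y])$ on $L$, hence a
$G_\xi$-invariant element of $\Lambda^2L_\QM$. We take for $W$ the smallest
subspace such that $\Lambda^2W$ contains all these elements.

Assume now that $G$ is not virtually nilpotent. The abelian group $L$ acts
on $\Hom(K,\bar\QM)$. Its eigencharacters form a finite set $\mathcal E$,
which is permuted by $G$. They do not all have finite order: otherwise a
subgroup of finite index of $G_0$ would act unipotently on the
abelianization of the Lie algebra of $K$, and would be nilpotent. So the
orthogonal $W$ of $\bigcap_{\lambda\in\mathcal E}\ker\lambda$ is nonzero and
$G$-stable.

The characters in $\mathcal E$ take their values in the units of a number
field. For each $\lambda\in\mathcal E$, choose a prime of degree one of this
field, modulo which the elements of $\mathcal E$ remain distinct. We take
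the residue characteristics $\ell_\lambda$ pairwise distinct. There is a
nonzero $\xi_\lambda\in\Hom(K,\FM_{\ell_\lambda})$, on which $L$ acts by the
reduction of $\lambda$. Let $\xi$ be the product of the $\xi_\lambda$. An
element of $G_\xi$ fixes each $\xi_\lambda$, hence each $\lambda$. So it
acts trivially on $W$, and $W\subset(\Lambda^1L_\QM)^{G_\xi}$.
\findem

We fix $\xi$ and $W$, and an element $g\in G_0$ whose image in $L_\QM$ is a
nonzero vector of $W$.

\subs{d}{Splitting of the bimodule}

\begin{proposition}\label{fibres}
Let $a\in A'\setminus\{0\}$. There is a standard quotient $\bar A'$ of $A'$,
of rank $d$, with the following properties.
\begin{description}
\item[1)] The image of $a$ in $\bar A'$ is a regular element.
\item[2)] The $(kG_0,\bar B)$-bimodule $\bar M=M\otimes_B\bar B$ is a finite
direct sum of nonzero sub-bimodules $\bar M_i$. There are an integer
$r\geq1$, central idempotents $\epsilon_i\in\bar B$ of degree $0$, and
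central units $z_i$ of $\epsilon_i\bar B$, homogeneous of nonzero degrees in
$L'$, such that
$$m=m\epsilon_i\quad\hbox{and}\quad g^rm=mz_i\qquad(m\in\bar M_i).$$
\end{description}
\end{proposition}

\dem
Write the left $kG_0$-module $M$ as a direct summand of a module of row
vectors. Right multiplication by $a$, extended by the identity on a
complement, is given by a square matrix $x$ over $kG_0$. This matrix is
invertible over $\Frac(kG_0)$. So $xy=c\cdot1$, for a matrix $y$ over $kG_0$
and a nonzero $c\in kG_0$. Choose a total order on $L$, and let $c_0\in kK$
be the leading coefficient of $c\in kK*L$.

Let $c_1$ be the product of the conjugates of $c_0$ under a right
transversal of $G_\xi$ in $G$. We apply Lemma \ref{finite} to $K$, to the
automorphisms induced by $G_\xi$, to the twist of $c_1$ by $\xi$, and to the
order $n$ of $\xi$. We get a simple module $U$, such that all the
$G$-conjugates of $c_0$ are invertible on $U\otimes\xi$. The image of $K$ in
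$\GL(U)$ has order prime to $n$. So an element of $G$ which fixes the
isomorphism class of $U\otimes\xi$ also fixes $\xi$.

Let $\mathfrak b\subset kK$ be the annihilator of the sum of the
$G$-conjugates of $U\otimes\xi$, and let $K_1\subset K$ be the kernel of the
action on this sum. Then $\Gamma=G/K_1$ is virtually abelian of rank $d$.
The group $G_0$ maps to $\Delta$, and $(\Delta/\Omega)_\QM=L_\QM$. Let
$\Sigma$ be the largest semisimple quotient of $k\Omega/\mathfrak
b\,k\Omega$. Set $\bar A=\Sigma*(\Gamma/\Omega)$, and let $\bar A'$ be the
corresponding quotient of $A'$. Then $\bar M$ is an invertible $(\bar A,\bar
A')$-bimodule. It identifies the centres of $\bar A$ and $\bar A'$ with one
algebra $Z$.

Let us prove 1). Since $c_0$ is a unit of $kK/\mathfrak b$, the element $c$
is regular in $(kK/\mathfrak b)*L$. So $a$ acts injectively on $M/\mathfrak
bM$. Let $L_0\subset\Gamma$ be a normal lattice of finite index, and let
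$\kappa$ be the fraction field of the central algebra $(kL_0)^\Gamma$. Then
$a$ acts bijectively on the finite dimensional space $\kappa\otimes
M/\mathfrak bM$, hence on its quotient $\kappa\otimes\bar M$. So $a$ is a
unit of $\kappa\otimes\bar A'$, and it is regular in $\bar A'$.

Let us prove 2). Let $C=\prod C_j\subset\bar A$ and $C'=\prod
C'_l\subset\bar A'$ be as in Lemma \ref{standard}; thus $C'$ is the centre
of $\bar B$. Let $F_j$ be the stabilizer of $C_j$ in $\Gamma/\Delta$. Its
elements lift to elements of $\Gamma$ fixing a given simple $\Sigma$-module.
By Clifford's theorem, we can multiply these lifts by elements of $\Omega$,
so that they fix a given simple constituent of the restriction of this
module to $K$. This constituent is a conjugate of $U\otimes\xi$. So $F_j$ is
contained in the image of a conjugate of $G_\xi$. Since $W$ is $G$-stable,
we get
$$W\subset\supp(F_j)\qquad\hbox{for every }j.$$

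Set $C^0=\prod_jC_j^{F_j^0}$. A power of $g$ has its image in $C$. Its
component in $C_j$ is a homogeneous unit, whose degree is a nonzero vector
of $W$. The group $F_j^0$ multiplies this component by roots of unity. So
some power $g^r$ is a unit of $C^0$, and none of its components is a scalar.

We now apply Theorem \ref{tori} to each pair $(C_j,C'_l)$ lying over the
same factor of $Z$. It shows that the generic fibre of $C^0\otimes_ZC'$ is a
product of fields $\Frac C'_l$, one for each $Z$-embedding
$\iota:C_j^{F_j^0}\to C'_l$. It also shows that $C^0\otimes_ZC'$ is \'etale
over $C'$, hence normal, above each prime of height one of $Z$. So the
idempotents of the generic fibre preserve the localizations of $\bar M$ at
these primes. Since $\bar M$ is projective over $C'$, it is the intersection
of these localizations. The idempotents therefore act on $\bar M$.

They commute with $G_0$ and with $\bar B$, because $G_0$ centralizes $C$.
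The $\bar M_i$ are their nonzero images. On the summand attached to $\iota$,
the element $g^r$ acts as $\iota(g^r)$. This is a nonscalar unit of the
Laurent polynomial ring $C'_l$, so it is homogeneous of nonzero degree.
\findem

\sect{5}{Lifting the splitting}

We now show that one of the idempotents of Proposition \ref{fibres} is
defined over $\Frac B$. We construct it as a formal series (a), prove that
it is stable under approximation (b), and deduce that the series is finite
(c). Theorem \ref{cover} follows in (d).

\subs{a}{Slopes}

Let $D$ be a ring with an automorphism, and let $D((t))$ be the
corresponding ring of skew Laurent series. For a vector or a matrix $x$ over
$D((t))$, we denote by $v(x)$ its $t$-adic valuation, and we set
$\|x\|=2^{-v(x)}$. This norm is ultrametric and submultiplicative.

Let $x\in\GL_n(D((t)))$ and $\mu>0$. We say that an idempotent matrix $E$
{\it splits $x$ at $\mu$} if it commutes with $x$, and if
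$$\mu^{-j}\|x^jE\|\to0\quad\hbox{and}\quad\mu^{j}\|x^{-j}(1-E)\|\to0
\qquad(j\to+\infty).$$
The next lemma is the slope decomposition of Dieudonn\'e, in a skew setting.

\begin{lemma}\label{slopes}
If $D$ is a skew field and $s$ is irrational, then some idempotent splits
$x$ at $2^{-s}$.
\end{lemma}

\dem
We view $x$ as an automorphism of a normed right $D((t))$-vector space. It
suffices to write this space as a direct sum of $x$-stable subspaces, on
each of which $v(x^jw)-v(w)-js_0$ is bounded for some $s_0\in\QM$ (here
$j\in\ZM$ and $w\neq0$).

Consider a cyclic subspace, with basis $w,\dots,x^{e-1}w$ and relation
$x^ew=\sum_{i<e}x^iwc_i$. Set $s_w=\min_iv(c_i)/(e-i)$. Give this subspace
the norm for which the basis is orthogonal and $x^iw$ has valuation $is_w$.
Then $x$ raises valuations by at least $s_w$. The operator $\bar x$ induced
on the associated graded space, which has dimension $e$, satisfies $\bar
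x^e\bar w\neq0$. So it is not nilpotent. As all norms are equivalent,
$v(x^jw)-js_w$ is bounded for $j\geq0$.

Let $s_0=a/b$, with $b>0$, be the minimum of $s_w$ over a basis of the whole
space. The semilinear bijection $\phi(w)=x^bwt^{-a}$ has bounded positive
powers, which do not tend to $0$. So it preserves a $D[[t]]$-lattice
$\mathcal L$. Fitting's lemma, applied to the quotients $\mathcal L/\mathcal
Lt^i$, gives $\mathcal L=\mathcal L_0\oplus\mathcal L_1$, where $\phi$ is
bijective on $\mathcal L_0\neq0$ and topologically nilpotent on $\mathcal
L_1$. The span of $\mathcal L_0$ is the set of $w$ with bounded negative
orbit under $\phi$, and the span of $\mathcal L_1$ is the set of $w$ with
$\phi^jw\to0$. So both are $x$-stable. The first has the required property,
and we apply induction to the second.
\findem

\subs{b}{Stability}

In the following lemma, $D$ is an arbitrary ring.

\begin{lemma}\label{stability}
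Given $c\geq1$ and $\mu>0$, there are $\varepsilon_0,c'>0$, depending only
on $c$ and $\mu$, with the following property. Let $E$ split $x$ at $\mu$,
let $\varepsilon\leq\varepsilon_0$, and let $P$ be a matrix such that
\begin{equation}\label{approx}
\begin{gathered}
\|x\|,\ \|x^{-1}\|,\ \|P\|\leq c,\qquad
\|P^2-P\|,\ \|xP-Px\|\leq\varepsilon,\\
\|xP\|\leq\mu/2,\qquad\|x^{-1}(1-P)\|\leq\mu^{-1}/2.
\end{gathered}
\end{equation}
Then $\|E-P\|\leq c'\varepsilon$.
\end{lemma}

\dem
For $j\geq0$, set
$$a_j=\mu^{-j}\|Px^jE\|,\qquad b_j=\mu^{-j}\|(1-P)x^jE\|,\qquad
S=\sup_j\mu^{-j}\|x^jE\|<\infty.$$
The matrices $Px-(xP)P$ and $(1-P)x^{-1}-x^{-1}(1-P)^2$ have norms
$O(\varepsilon)$. So there is $c_1$, depending only on $c$ and $\mu$, such
that
$$a_{j+1}\leq\max(a_j/2,\ c_1\varepsilon S),\qquad
b_j\leq\max(b_{j+1}/2,\ c_1\varepsilon S).$$
Since $(b_j)$ is bounded, we get $b_j\leq c_1\varepsilon S$ for all $j$.
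Also $a_j\leq\max(a_0,c_1\varepsilon S)$. If $c_1\varepsilon<1$, it follows
that $S\leq a_0\leq c\|E\|$. Hence $\|(1-P)E\|=b_0\leq
cc_1\varepsilon\|E\|$.

The same argument for $(x^{-1},1-E,1-P,\mu^{-1})$ gives $\|P(1-E)\|\leq
cc_1\varepsilon\|1-E\|$, after enlarging $c_1$. Now $E-P=(1-P)E-P(1-E)$, so
$$\|E-P\|\leq cc_1\varepsilon\max(1,\|E\|).$$
If $cc_1\varepsilon<1$, this implies $\|E\|\leq c$, and then $\|E-P\|\leq
c^2c_1\varepsilon$.
\findem

\subs{c}{Finiteness of the series}

The right $B$-module $M$ is finitely generated and projective. We write
$M=\pi B^n$, where $\pi$ is an idempotent matrix. We let $G$ act trivially
on $(1-\pi)B^n$. This gives a morphism $\rho:G\to\GL_n(B)$, and we set
$x=\rho(g)$.

Choose one quotient as in Proposition \ref{fibres}, and one of the elements
$z_i$, say $z_1$. Choose a surjection $\chi:L'\to\ZM$ and an irrational
number $s$, such that
\begin{equation}\label{choice}
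0<s<\chi(\deg z_1)/r.
\end{equation}
View $\chi$ as a morphism $H_0\to\ZM$, and let $t$ be a preimage of $1$. Set
$R=k[\ker\chi]$ and $D=\Frac R$. Then
$$B=R[t^{\pm1}]\subset D[t^{\pm1}]\subset\Frac B\subset D((t)).$$
By Lemma \ref{slopes}, some $E\in\Mat_n(D((t)))$ splits $x$ at $2^{-s}$.

\begin{proposition}\label{rational}
$E$ is nonzero, belongs to $\Mat_n(D[t^{\pm1}])$, and commutes with
$\rho(G_0)$.
\end{proposition}

\dem
Consider any quotient as in Proposition \ref{fibres}. We have $\bar B=\bar
R[t^{\pm1}]$, where $\bar R$ is the image of $R$. The projection of $\bar
B^n$ on $\bar M_i$ is a matrix $e_i$, which commutes with $\rho(G_0)$ and
satisfies $x^re_i=z_ie_i$. Set $s_i=\chi(\deg z_i)/r$. We add to the list
$e_0=1-\pi$, with $s_0=0$, if this matrix is nonzero. Then
\begin{equation}\label{pure}
v(x^je_i)-js_i\quad\hbox{and}\quad\deg_t(x^je_i)-js_i\quad
\hbox{are bounded for }j\in\ZM.
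\end{equation}
If $E$ were zero, then $v(x^{-j})+js$ would tend to $+\infty$ over $B$,
hence over $\bar B$. In the quotient chosen above, this contradicts
(\ref{choice}) and (\ref{pure}). So $E\neq0$.

For each $\alpha\in R\setminus\{0\}$, choose a quotient as in Proposition
\ref{fibres}, in which $\alpha$ is regular. The ring $\bar R$ is free of
finite rank over a central Laurent polynomial ring. So it has an Artinian
ring of fractions $D_\alpha$, in which $\alpha$ is a unit. Set
$$E_\alpha=\sum_{s_i>s}e_i\in\Mat_n(D_\alpha[t^{\pm1}]).$$
By (\ref{pure}), $E_\alpha$ splits $x$ at $2^{-s}$ over $D_\alpha((t))$, and
$1-E_\alpha$ splits $x$ at $2^{s}$ over $D_\alpha((t^{-1}))$.

Finitely many nonzero elements of $R$ are all units in $D_\alpha$, when
$\alpha$ is their product. So there is an ultrafilter on $R\setminus\{0\}$,
such that each nonzero element of $R$ is a unit in $D_\alpha$ for almost all
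$\alpha$. We obtain an embedding of $D$ in the ultraproduct of the
$D_\alpha$, which is compatible with conjugation by $t$. Write
$E=\sum_iE^{(i)}t^i$, and represent each coefficient $E^{(i)}$ by a family
$(E^{(i)}_\alpha)_\alpha$, taken to be zero if $E^{(i)}=0$.

Fix $q\geq1$ such that $\|x^qE\|\leq\mu/2$ and
$\|x^{-q}(1-E)\|\leq\mu^{-1}/2$, where $\mu=2^{-qs}$. Let $c\geq1$ bound the
norms of $x^{q}$, $x^{-q}$ and $E$. Given $\varepsilon>0$, the truncation
$P=\sum_{i\leq N}E^{(i)}t^i$ satisfies (\ref{approx}) for $x^q$, as soon as
$N$ is large. These inequalities amount to finitely many equations between
the coefficients of Laurent polynomials. So for almost all $\alpha$, they
hold for $P_\alpha=\sum_{i\leq N}E^{(i)}_\alpha t^i$. For $\varepsilon$
small, Lemma \ref{stability} gives $\|E_\alpha-P_\alpha\|\leq
c'\varepsilon$. Since $c'$ does not depend on $\varepsilon$, $N$ or
$\alpha$, we conclude that for each integer $m$,
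\begin{equation}\label{congruence}
E_\alpha\equiv\sum_{i\leq m}E^{(i)}_\alpha t^i\pmod{t^{m+1}}
\qquad\hbox{for almost all }\alpha.
\end{equation}
In particular, the valuations of almost all the $E_\alpha$ have a common
lower bound.

Let us repeat this argument over $D((t^{-1}))$, for $1-E_\alpha$ and an
idempotent which splits $x$ at $2^s$. We find that the degrees of almost all
the $E_\alpha$ have a common upper bound $m_0$. Then (\ref{congruence})
gives $E^{(i)}=0$ for $i>m_0$. So $E$ is a Laurent polynomial, represented
by the family $(E_\alpha)$. Since the $E_\alpha$ commute with $\rho(G_0)$,
so does $E$.
\findem

\subs{d}{End of proof of Theorem \ref{cover}}

Set $Q=\Frac B$, so that $V=M\otimes_BQ=\pi Q^n$. By Proposition
\ref{rational}, $EQ^n$ is a nonzero $G_0$-stable subspace of $Q^n$. Since
$s>0$, we have $v(x^jw)\to+\infty$ for each $w$ in this subspace. As $x$ is
the identity on $(1-\pi)Q^n$, it follows that $EQ^n\subset V$. Let $V_0$ be
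a simple $(kG_0,Q)$-sub-bimodule of $EQ^n$.

Let $\mathcal L$ be a lattice in $V_0$ over the valuation ring of $v$ in
$Q$. For $y\in G_0$, set
$$\delta(y)={\rm length}\,\big(\mathcal L/(\mathcal L\cap y\mathcal L)\big)
-{\rm length}\,\big(y\mathcal L/(\mathcal L\cap y\mathcal L)\big).$$
This defines a morphism $\delta:G_0\to\ZM$, which depends only on the
isomorphism class of the bimodule $V_0$. For $j$ large, $g^j\mathcal L$ is
strictly contained in $\mathcal L$. So $\delta(g)>0$.

The spaces $yV_0h$, for $y\in G$ and $h\in H$, are simple
$(kG_0,Q)$-bimodules. Their sum is a right $\QC'$-subspace, so it is $V$.
Thus $V$ is semisimple, and its isotypic components are permuted by $G$ and
by $H$. They are finite dimensional over $Q$, so the nonzero elements of
$kG_0$ act bijectively on them. By Lemma \ref{decomposition}, the stabilizer
$G_1\supset G_0$ of the component of $V_0$ is the kernel of a partial
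grading.

For $y\in G_1$, we have $yV_0\simeq V_0$, so $\delta$ is invariant under
conjugation by $y$. Therefore
$H^1(G_1,\QM)=H^1(G_0,\QM)^{G_1}\neq0$.
\findem

\sect{6}{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

{\it 1. Proof of Theorem \ref{main} when $k$ is algebraically closed.} We
use induction on the Hirsch length of $G$. If $G=1$, then $M$ has dimension
one by Lemma \ref{rank}, so $H=1$. If $b_1(G)>0$, we apply both parts of
Proposition \ref{induction} to a surjection $G\to\ZM$, whose kernel has
smaller Hirsch length. In general, Theorem \ref{cover} gives a partial
grading, whose kernel $G_1$ has the same Hirsch length as $G$ and satisfies
$b_1(G_1)>0$. We have just proved the theorem for $G_1$, so Proposition
\ref{induction}, 1) applies.

\medskip

{\it 2. Proof of Theorem \ref{main} in general.} Let $\bar k$ be an
algebraic closure of $k$. The bimodule $M\otimes\bar k$ has a monomial
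generator, which gives an isomorphism $\sigma$ and a character
$\lambda:G\to\bar k^\times$. The group $G$ acts on the $k$-line
$M\otimes_{A'}k$ by $\lambda$, so $\lambda$ takes its values in $k^\times$.
The linear equations (\ref{monomial}) are then defined over $k$, so they
have a nonzero solution $m\in M$. The sub-bimodule $Am=mA'$ is free on each
side, and $m$ is a monomial generator of it. We conclude by Lemma \ref{sub}.

\medskip

{\it 3. Proof of Corollary \ref{cor}.} Assertion 1) follows from
(\ref{monomial}). Let $\alpha:kH\to kG$ be an isomorphism, and let $M=kG$,
on which $kH$ acts on the right through $\alpha$. A monomial generator of
$M$ is a unit $u$, and (\ref{monomial}) reads
$\alpha(\sigma(g))=\lambda(g)^{-1}u^{-1}gu$. This is 2). By Theorem
\ref{main}, the natural morphism $\Hom(G,k^\times)\rtimes\Aut(G)\to
\Pic_k(kG)$ is surjective. Its kernel consists of the elements which act on
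$kG$ by inner automorphisms. By Lemma \ref{unique}, these are the inner
automorphisms of $G$. This proves 3).
\findem

\end{document}
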